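\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\ey}{\mathbf{e}_y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Prandtl--Batchelor eddies and their degenerate points]{Prandtl--Batchelor eddies in steady axisymmetric and plane inviscid flow: existence and the cusp at the degenerate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Prandtl--Batchelor eddy is a bounded region of rotational flow which is held in a uniform stream and enclosed by a vortex sheet. We prove that such eddies exist, both in axisymmetric and in plane flow. If the stream has unit speed and $\beta>0$ is the jump of the squared speed across the sheet, then an eddy exists if and only if $\beta<1$. The sheet that we construct is analytic except at two degenerate points on the axis. There it ends in cusps, and the outer speed tends to $\sqrt\beta$. Cusps are shown to occur in every eddy with $\beta>0$. The axisymmetric eddies converge to Hill's spherical vortex as $\beta\to0$. As $\beta\to1$ they become slender, and their profile converges to the lemniscatic cosine.
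\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
We study the free boundary problem
\begin{equation}\label{P}
\begin{cases}
\dv(x^{1-d}\nabla\psi)=0&\text{in }\Omega,\\
\dv(x^{1-d}\nabla\psi)=\omega x^{d-1}&\text{in }D,\\
\psi=0&\text{on }\Gamma\cup\{x=0\},\\
q_+^2-q_-^2=\beta&\text{on }\Gamma,\\
d\,x^{-d}\psi\to1&\text{as }|(x,y)|\to\infty
\end{cases}
\end{equation}
in the half-plane $\R^2_+=\{(x,y)\mid x>0\}$. The $y$-axis is the axis of symmetry. The case $d=2$ is axisymmetric flow in $\R^3$, and $d=1$ is symmetric plane flow. The unknown curve $\Gamma$ separates a bounded eddy $D$ from the irrotational region $\Omega$. The speed is $q=x^{1-d}|\nabla\psi|$, and $q_+$, $q_-$ are its limits on $\Gamma$ from $\Omega$ and from $D$. The constants $\omega>0$ and $\beta$ measure the vorticity in the eddy and the jump of Bernoulli's constant. We call the two points where $\Gamma$ meets the axis the \emph{degenerate points}.

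The local behavior of Bernoulli-type free boundaries at degenerate points has been studied intensively since V\u{a}rv\u{a}ruc\u{a} and Weiss gave their geometric proof of the Stokes conjecture \cite{VW1}. The possible profiles of an axisymmetric free surface under gravity were listed in \cite{VW2} for irrotational flow, and by Du, Huang and Pu \cite{DHP} for flow with vorticity. At a point of the axis where the Bernoulli speed is positive, these lists contain only cusps. Later work, in the axisymmetric and the plane setting, has shortened the lists or weakened the hypotheses \cite{DY,DPY,DYZ}. All these results start from a given solution. It is a separate question whether there are global rotational flows with a Bernoulli-type free boundary and such a singular point. A classical instance of this question is the two-phase problem \eqref{P}.

Problem \eqref{P} comes from the limit of vanishing viscosity. By the theorem of Prandtl and Batchelor \cite{Ba1}, a region of closed streamlines has in this limit constant vorticity if $d=1$, and vorticity proportional to $x$ if $d=2$. Batchelor \cite{Ba2} proposed in 1956 that a steady wake tends to such a region, bounded by a vortex sheet which closes in a cusp. Childress \cite{Chi} analyzed slender eddies formally. Sadovskii \cite{Sa} computed a one-parameter family of plane solutions of \eqref{P}, which was recomputed by Moore, Saffman and Tanveer \cite{MST}. For the role of these flows in the theory of separation see \cite{Che}.

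Rigorous existence results concern the case $\beta=0$, in which there is no sheet. For $d=2$ this is Hill's spherical vortex \cite{Hi}, whose uniqueness is due to Amick and Fraenkel \cite{AF}. For $d=1$ it is the touching pair of vortex patches, constructed only recently by Huang and Tong \cite{HT} and by Choi, Jeong and Sim \cite{CJS}. For $\beta\ne0$, the model has motivated a local regularity theory \cite{CJK,DFS}. Acker \cite{Ack} solved a version in a bounded convex domain, where the sheet has no degenerate point. Meyer, Niebel and Seis \cite{MNS} constructed nearly spherical drops in which surface tension balances the jump. We know of no earlier existence proof for \eqref{P} with any $\beta\neq0$, in either geometry.

Here we determine all $\beta>0$ for which \eqref{P} is solvable. We regard $x^{-d}\psi$ as a function on $\R^{d+3}$. This device is classical for virtual masses \cite{Pa} and for vortex rings \cite{Ni,AF}. In these variables the eddy is an extremal of a scale-invariant inequality, and the sheet contributes a term with the Hardy weight $x^{-2}$. The condition $\beta<1$ is exactly the condition under which the Dirichlet integral controls this term. Since the weight is decreasing, symmetrization applies, as in the work of Garabedian, Lewy, Schiffer and Spencer on cavities \cite{GS,GLS}. It forces the eddy to meet the axis. What remains is to rule out an infinitely long thin tail and to describe the flow at the degenerate points, where the known regularity theory does not apply.

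\subsection{Definitions and notations}
\begin{definition}\label{def}
An \emph{eddy} with parameters $(\omega,\beta)$ consists of a number $\ell>0$, a function $R\in C[-\ell,\ell]$ and a function $\psi\in C(\overline{\R^2_+})$ with the following properties.
\begin{enumerate}
\item[(i)] $R>0$ in $(-\ell,\ell)$, $R(\pm\ell)=0$, and $\Gamma=\{(R(y),y)\mid |y|<\ell\}$ is locally a $C^{1,\alpha}$ curve.
\item[(ii)] With $D=\{0<x<R(y)\}$ and $\Omega=\R^2_+\setminus\overline D$, the function $\psi$ is $C^2$ in $D\cup\Omega$, is $C^1$ up to $\Gamma$ from each side, and satisfies \eqref{P}.
\item[(iii)] $x^{-d}\psi$ is bounded.
\end{enumerate}
\end{definition}

No regularity is required at the degenerate points $(0,\pm\ell)$, and (iii) holds whenever the velocity is bounded. We extend $R$ by zero. The radial and axial components of the velocity are
\[
\q=x^{1-d}(-\psi_y,\psi_x),
\]
and $\ey=(0,1)$. We write $f^\pm=\max(\pm f,0)$, and $I_E$ is the characteristic function of $E$. The function $\cl$ is the solution of $\cl''=-2\cl^3$, $\cl(0)=1$, $\cl'(0)=0$ on the interval $|\eta|\le\int_0^1(1-t^4)^{-1/2}dt$ between its first zeros, extended by zero. It is one arch of the lemniscatic cosine.

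\subsection{Main results}
The first result gives existence, together with the behavior at the degenerate points.

\begin{theorem}[Existence]\label{T1}
Let $d\in\{1,2\}$, $\omega>0$ and $0<\beta<1$. Then there is an eddy with parameters $(\omega,\beta)$ such that:
\begin{enumerate}
\item[(i)] $R$ is even, real analytic in $(-\ell,\ell)$ and strictly decreasing on $[0,\ell]$;
\item[(ii)] $R\in C^1[-\ell,\ell]$ and $R'(\pm\ell)=0$;
\item[(iii)] $\q$ extends continuously to $\overline\Omega$ and to $\overline D$. At the degenerate points its value is $\sqrt\beta\,\ey$ from $\Omega$ and $0$ from $D$.
\end{enumerate}
The velocity is a bounded weak solution of the steady Euler equations in $\R^{d+1}$ with continuous pressure.
\end{theorem}

The second result applies to all eddies. It shows that the cusps cannot be avoided and that the range of $\beta$ is sharp.

\begin{theorem}[Degenerate points]\label{T2}
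Let $d\in\{1,2\}$. For every eddy with $\beta>0$,
\[
\lim_{|y|\uparrow\ell}\frac{R(y)}{\ell-|y|}=0\qquad\text{and}\qquad\beta<1 .
\]
Hence, for $\beta>0$, an eddy exists if and only if $\beta<1$.
\end{theorem}

The third result identifies the axisymmetric eddies at the two ends of this range.

\begin{theorem}[Limiting profiles]\label{T3}
Let $d=2$, fix $\omega>0$, and let $R_\beta$, $\q_\beta$ belong to any of the eddies constructed in the proof of Theorem \ref{T1}.
\begin{enumerate}
\item[(i)] As $\beta\to0$, we have $\q_\beta-\q_H\to0$ in $L^2(\R^3)$, where $\q_H$ is Hill's vortex of radius $\sqrt{15/(2\omega)}$.
\item[(ii)] As $\eps=1-\beta\to0$, we have $R_\beta(L_*\eta)/R_*\to\cl(\eta)$ for every $\eta\ne0$, where
\[
R_*^2=\frac{4\sqrt{3\eps}}{\omega},\qquad L_*=R_*\sqrt{\frac{\log(1/\eps)}{\eps}} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $d=1$, Theorem \ref{T1} provides Sadovskii's flows for all $\beta\in(0,1)$. We do not prove that the eddy is unique or depends continuously on $\beta$. We also do not treat $\beta<0$, or the selection of $\beta$ by viscosity.
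\end{remark}

The paper is organized as follows. Section 2 relates \eqref{P} to the Euler equations and passes to $\R^{d+3}$. Section 3 solves the variational problem. Section 4 shows that the minimizer is an eddy. Section 5 treats the degenerate points and completes the proofs of Theorems \ref{T1} and \ref{T2}. Theorem \ref{T3} is proved in Section 6.

\section{Mathematical setting of the physical problem}

\subsection{The Euler flow}
Given an eddy, extend $\q$ to $\R^{d+1}$ by rotation if $d=2$, and by reflection if $d=1$. This field is divergence free and tangent to $\Gamma$ on both sides. Its scalar vorticity is $\dv(x^{1-d}\nabla\psi)$. Define
\[
p=\tfrac12(1-q^2)\ \text{ in }\Omega,\qquad p=\tfrac12(1-\beta-q^2)+\omega\psi\ \text{ in }D .
\]
Then $(\q\cdot\nabla)\q+\nabla p=0$ in $\Omega$ and in $D$. The fourth line of \eqref{P} says that $p$ is continuous across $\Gamma$. If $\q$ is bounded, the two degenerate points are negligible, and $(\q,p)$ is a weak solution of the Euler equations in $\R^{d+1}$.

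Replacing $\psi$ by $\tau^d\psi(x/\tau,y/\tau)$ changes $(\omega,\beta)$ into $(\tau^{-d}\omega,\beta)$. It therefore suffices to find an eddy for one value of $\omega$.

\subsection{The problem in $\R^{d+3}$}
Let $n=d+3$. We write $X=(\xi,y)\in\R^{d+2}\times\R$ and $x=|\xi|$, and we identify functions and sets in the $(x,y)$ half-plane with axially symmetric ones in $\R^n$. Lebesgue measure is normalized so that $d\xi=x^{d+1}dx$ on such functions. Balls $B_r(Z)$ and the Laplacian are those of $\R^n$. Set
\[
u=d\,x^{-d}\psi,\qquad v=1-u .
\]
Since $\dv(x^{1-d}\nabla\psi)=\frac xd\Delta u$, problem \eqref{P} becomes
\begin{equation}\label{Pu}
\Delta u=0\ \text{ in }\Omega,\qquad \Delta u=d\omega x^{d-2}\ \text{ in }D,\qquad
|\nabla u^+|^2-|\nabla u^-|^2=\frac{d^2\beta}{x^2}\ \text{ on }\Gamma,
\end{equation}
with $u=0$ on $\Gamma$ and $u\to1$ at infinity. The axis has codimension $d+2\ge3$, so it is removable for bounded harmonic and subharmonic functions. By the maximum principle, $0<u<1$ in $\Omega$ and $u<0$ in $D$. We also have
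\begin{equation}\label{vel}
\q=\Big(-\frac xd u_y,\ u+\frac xd u_x\Big),\qquad
\int|\nabla v|^2\,dX=d^2\int_{\R^2_+}|\q-\ey|^2x^{d-1}\,dx\,dy .
\end{equation}
The second identity follows by one integration by parts. It holds for every axially symmetric $v$ in
\[
\dot H^1=\{v\in L^{2n/(n-2)}(\R^n)\mid\nabla v\in L^2\},
\]
with $\q$ defined by the first identity.

\begin{lemma}\label{slice}
Let $v\in\dot H^1$ and $\delta>0$. For almost every $y$,
\[
\int|\nabla_\xi v(\xi,y)|^2\,d\xi\ \ge\ d^2\delta^2\int_{\{v(\cdot,y)\ge\delta\}}x^{-2}\,d\xi .
\]
\end{lemma}

\begin{proof}
By symmetrization we may assume that $g=v(\cdot,y)$ is radial and nonincreasing. Let $\rho$ be the radius of $\{g\ge\delta\}$. Then
\[
\delta^2\le\Big(\int_\rho^\infty|g'|\,dx\Big)^2\le\frac{\rho^{-d}}d\int g'^2x^{d+1}dx,
\qquad\text{and}\qquad \int_{\{g\ge\delta\}}x^{-2}d\xi=\frac{\rho^d}d .\qedhere
\]
\end{proof}

\section{The variational problem}

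For $0\le\beta<1$ and $v\in\dot H^1$, define
\[
\cE_\beta(v)=\int|\nabla v|^2\,dX-d^2\beta\int_{\{v\ge1\}}x^{-2}\,dX,\qquad
\cP(v)=\int x^{d-2}(v-1)^+\,dX .
\]
Lemma \ref{slice} gives
\begin{equation}\label{coer}
\cE_\beta(v)\ge(1-\beta)\int|\nabla v|^2\,dX .
\end{equation}
Let
\[
\mu=\mu_\beta=\inf\{\cE_\beta(v)\mid v\in\dot H^1,\ \cP(v)=1\}.
\]
No symmetry is imposed on the competitors. A dilation by the factor $\tau$ multiplies $\cE_\beta$ by $\tau^{d+1}$ and $\cP$ by $\tau^{2d+1}$. Hence
\begin{equation}\label{ineq}
\cE_\beta(v)\ge\mu\,\cP(v)^\theta\quad\text{for all }v\in\dot H^1,\qquad\theta=\frac{d+1}{2d+1}.
\end{equation}
We call $v$ \emph{monotone} if it is a nonnegative function of $x$ and $|y|$ which is nonincreasing in both.

\begin{proposition}\label{exist}
There is a minimizing sequence of monotone functions. Every such sequence has a subsequence converging weakly in $\dot H^1$ to a monotone minimizer. In particular $\mu>0$.
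\end{proposition}

\begin{proof}
Given $v$ with $\cP(v)=1$, apply to $v^+$ Steiner symmetrization in $y$ and then Schwarz symmetrization in $\xi$. The result is monotone. The Dirichlet integral does not increase \cite{BS}. The two weighted integrals do not decrease, because $x^{-2}$ and $x^{d-2}$ are independent of $y$ and nonincreasing in $x$. A dilation with $\tau\le1$ restores $\cP=1$ without increasing $\cE_\beta$. This proves the first assertion.

Let $v_j$ be a monotone minimizing sequence. By \eqref{coer} it is bounded in $\dot H^1$. We may assume that $v_j\to v$ weakly, almost everywhere, and in $L^p_{\rm loc}$ for $p<2n/(n-2)$. The sets $D_j=\{v_j\ge1\}$ satisfy
\begin{equation}\label{Dj}
|D_j|+\int_{D_j}x^{-2}\,dX\le C,
\end{equation}
by Sobolev's inequality and Lemma \ref{slice}. By monotonicity, $x^{d+2}|y|\le C$ on $D_j$.

Put $w_j=(v_j-1)^+$. Outside the cylinder $\{x\le K,\ |y|\le K\}$, the support of $w_j$ is thin in the $\xi$ directions where $|y|>K$, and thin in the $y$ direction where $x>K$. By Poincar\'e's inequality, the $L^2$ norm of $w_j$ outside this cylinder tends to zero as $K\to\infty$, uniformly in $j$. Thus $w_j\to(v-1)^+$ in $L^2(\R^n)$. Since \eqref{Dj} bounds $\int_{D_j}x^{2d-4}dX$, the Cauchy--Schwarz inequality gives $\cP(v)=1$.

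By Lemma \ref{slice}, the region $\{|y|>K\}$ makes a nonnegative contribution to $\cE_\beta(v_j)$. In $\{|y|<K\}$ we use three facts: $x^{-2}$ is locally integrable, $\limsup I_{D_j}\le I_{\{v\ge1\}}$ almost everywhere, and $\int_{D_j\cap\{x>K'\}}x^{-2}dX\le C/K'^2$. They give
\[
\mu\ge\int_{\{|y|<K\}}|\nabla v|^2\,dX-d^2\beta\int_{\{v\ge1,\ |y|<K\}}x^{-2}\,dX .
\]
Letting $K\to\infty$ shows that $v$ is a minimizer. Finally $\mu>0$ by \eqref{coer}.
\end{proof}

From now on $v$ is a monotone minimizer, and
\[
u=1-v,\qquad w=(v-1)^+=u^-,\qquad\lambda=\theta\mu/2 .
\]
Until the end of Section 5, constants may depend on $v$. For all $t\ge0$ we have $t^\theta\ge1+\theta(t-1)-(t-1)^2$. So \eqref{ineq} yields, for every $\tilde v\in\dot H^1$,
\begin{equation}\label{min}
\cE_\beta(\tilde v)-\cE_\beta(v)\ge2\lambda\,\delta\cP-\mu(\delta\cP)^2,\qquad\delta\cP=\cP(\tilde v)-1 .
\end{equation}

\begin{lemma}\label{basic}
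\begin{enumerate}
\item[(i)] In the sense of distributions, $-\Delta v\ge\lambda x^{d-2}I_{\{v\ge1\}}$ and $-\Delta w\le\lambda x^{d-2}$. Moreover $v$ is bounded.
\item[(ii)] The function $v$ is continuous in $\{x>0\}$, and $x$ is bounded on $\{v\ge1\}$.
\item[(iii)] In $\{x>0\}$ we have $\Delta u=0$ where $u>0$, and $\Delta u=\lambda x^{d-2}$ where $u<0$. In the interior of $\{u\le0\}$ we have $u<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $0\le\varphi\in C_0^\infty(\R^n)$ and $t>0$. For $\tilde v=v+t\varphi$, the set $\{\tilde v\ge1\}$ contains $\{v\ge1\}$, and $\delta\cP\ge t\int_{\{v\ge1\}}x^{d-2}\varphi$. For $\tilde v=\min(v,1)+(w-t\varphi)^+$, this set is unchanged, and $\delta\cP\ge-t\int x^{d-2}\varphi$. In both cases $\delta\cP=O(t)$. Letting $t\to0$ in \eqref{min} gives the two inequalities. Since $x^{d-2}\in L^p_{\rm loc}$ for some $p>n/2$, the local maximum principle \cite[Theorem 8.17]{GT} gives
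\begin{equation}\label{sup}
\sup_{B_r(Z)}w\le C\Big(r^{-n}\int_{B_{2r}(Z)}w^2\,dX\Big)^{1/2}+Cr^d
\end{equation}
for all $Z$ and $r$. Hence $v$ is bounded.

(ii) Let $r\le\min\{1,x(Z)/2\}$. Replace $u$ in $B_r(Z)$ by the harmonic function $h$ with the same boundary values. Then $|\delta\cP|\le Cx(Z)^{d-2}r^n$, and \eqref{min} gives
\begin{equation}\label{harm}
\int_{B_r(Z)}|\nabla(u-h)|^2\,dX\le C\max\{1,x(Z)^{-2}\}\,r^n .
\end{equation}
By Morrey's growth argument, $v$ is locally H\"older continuous in $\{x>0\}$, and uniformly so in $\{x\ge1\}$. As $v\in L^{2n/(n-2)}$, it tends to zero uniformly as $x\to\infty$.

(iii) The equations follow from \eqref{min} with variations supported in the open sets $\{u>0\}$ and $\{u<0\}$. The last claim follows from (i) and the strong minimum principle.
\end{proof}

\section{The free boundary away from the degenerate points}

In this section $0<\beta<1$. We put $\Gamma=\{u=0\}\cap\{x>0\}$. By Lemma \ref{basic}(iii), this is the boundary of $\{u>0\}$ in $\{x>0\}$. Let
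\[
J(u;B)=\int_B\big(|\nabla u|^2+d^2\beta x^{-2}I_{\{u>0\}}\big)\,dX .
\]
If $\tilde u=u$ outside a ball $B$ and $|\delta\cP|\le1$, then \eqref{min} gives
\begin{equation}\label{almost}
J(u;B)\le J(\tilde u;B)+C\int_Bx^{d-2}\,|\tilde u^--u^-|\,dX .
\end{equation}

\begin{lemma}\label{lip}
We have $|\nabla u|\le C/x$. If $Z\in\overline{\{u>0\}}$ and $0<r\le x(Z)/2$, then
\begin{equation}\label{nondeg}
\sup_{B_r(Z)}u^+\ge c\,r/x(Z).
\end{equation}
\end{lemma}

\begin{proof}
Competitors which lower $u^+$ and keep $u^-$ produce no error in \eqref{almost}. These are the only competitors used in the non-degeneracy lemma of Alt and Caffarelli \cite[Lemma 3.4]{AC}, which therefore gives \eqref{nondeg}.

For the gradient bound we use an argument of the kind found in \cite{ACF,DT}. Let $Z\in\Gamma$ and $U(X)=u(Z+c_0x(Z)X)$, with $c_0$ small and fixed. In $B_1$, uniformly in $Z$, the function $U$ is bounded, $\Delta U^\pm\ge-C$, and \eqref{harm} holds with right-hand side $Cr^n$. Put
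\[
a(r)^2=r^{-n}\int_{B_r}|\nabla U|^2,\qquad a_\pm(r)^2=r^{-n}\int_{B_r}|\nabla U^\pm|^2 .
\]
Caccioppoli's inequality gives $a(1/4)\le C$. The almost monotonicity theorem \cite[Theorem 1.3]{CJK} applies to continuous nonnegative functions with disjoint positivity sets and Laplacians bounded below. It gives $a_+(r)a_-(r)\le C$ for $r\le1/4$.

We claim that there is a $K$ such that $a(r)\ge K$ implies $a(r/2)\le a(r)/2$. Otherwise there are points $Z_j$ and radii $r_j$ for which $a(r_j)\to\infty$ and $a(r_j/2)>a(r_j)/2$. By \eqref{harm}, a subsequence of $U(r_j\,\cdot)/(r_ja(r_j))$ converges in $B_1$, locally uniformly and in $H^1_{\rm loc}$, to a harmonic function $H$ with $H(0)=0$. The bound on $a_+a_-$ shows that $H$ does not change sign. Thus $H\equiv0$, which contradicts $a(r_j/2)>a(r_j)/2$.

By the claim, $a(r)$ is bounded. Morrey's estimate then gives $|U(X)|\le C|X|$. Interior estimates in $\{u\ne0\}$ complete the proof.
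\end{proof}

\begin{proposition}\label{reg}
There are $\ell\in(0,\infty]$ and an even, positive, analytic function $R$ on $(-\ell,\ell)$, nonincreasing in $|y|$, whose graph is $\Gamma$. If $\ell<\infty$, then $R(y)\to0$ as $|y|\to\ell$. The function $u$ is analytic up to $\Gamma$ from both sides and satisfies \eqref{Pu} with $\omega=\lambda/d$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Blow-up.} Fix $Z\in\Gamma$ and let $Q^2=d^2\beta/x(Z)^2$. By Lemma \ref{lip}, $u(Z+rX)/r$ converges locally uniformly, along a sequence $r\to0$, to a function $U$ with $0\in\partial\{U>0\}$. The error in \eqref{almost} is $O(r^{n+1})$. By the usual cut-off argument, $U$ is a local minimizer of
\[
\int\big(|\nabla U|^2+Q^2I_{\{U>0\}}\big).
\]
It depends only on the two meridian variables, so it is a local minimizer in the plane. The free boundary of such a minimizer is $C^1$ by \cite{ACF}, and hence $C^{1,\alpha}$ by \cite{Ca}. We blow up $U$ at the origin and take a diagonal sequence. This gives $r_j\to0$ and a unit vector $\nu$ such that, locally uniformly,
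\begin{equation}\label{twoplane}
\frac{u(Z+r_jX)}{r_j}\to\alpha_+(X\cdot\nu)^+-\alpha_-(X\cdot\nu)^-,\qquad\alpha_+^2-\alpha_-^2=Q^2 .
\end{equation}

\textbf{Step 2. Regularity.} Suppose that a piecewise smooth comparison function with one-sided slopes $\alpha'_+>0$ and $\alpha'_-\geq0$ touches $u$ from below at $Z$. By \eqref{twoplane}, its normal is $\nu$, and $\alpha_+'\le\alpha_+$, $\alpha_-'\ge\alpha_-$. If it touches from above, the inequalities are reversed. Hence $u$ satisfies, in the viscosity sense,
\[
u^+_\nu=G(u^-_\nu,X),\qquad G(t,X)=(t^2+d^2\beta x^{-2})^{1/2}.
\]

We now use \cite[Theorem 1.3]{DFS}. Let $U$ be a Lipschitz viscosity solution of such a problem in $B_1$, with a right-hand side that is bounded and continuous in each phase. The theorem gives $\delta>0$ such that the free boundary is $C^{1,\alpha}$ in $B_{1/2}$ whenever
\[
B_1\cap\{X\cdot\nu\le-\delta\}\subset B_1\cap\{U^+=0\}\subset\{X\cdot\nu\le\delta\}.
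\]
The constants depend only on the bounds for the data. Our $G$ satisfies the hypotheses (H1)--(H3) of that paper, and the flatness condition holds at scale $r_j$ by \eqref{twoplane} and \eqref{nondeg}. So $\Gamma$ is $C^{1,\alpha}$, and $u$ is $C^{1,\alpha}$ up to $\Gamma$ from both sides.

By Hopf's lemma, both one-sided gradients are nonzero. The partial hodograph transform then gives an elliptic transmission problem in divergence form with analytic data. Tangential difference quotients and Schauder estimates give smoothness, and analyticity follows from \cite{KNS}.

\textbf{Step 3. $\Gamma$ is a graph.} Suppose that the normal to $\Gamma$ at $Z$ is parallel to the axis. By evenness in $y$, we may assume that $y(Z)>0$. Then $\{u>0\}$ lies above $Z$, and $u_y>0=u_x$ at $Z$ from both sides. Recall that $u_x\ge0$.

Above $\Gamma$ we have $\Delta u_x=(d+1)x^{-2}u_x$ and $u_x\not\equiv0$. Hopf's lemma gives $u_{xy}(Z)>0$ from above. From below, $u_{xy}(Z)\le0$. Thus the derivative of $|\nabla u^+|^2-|\nabla u^-|^2$ along $\Gamma$, in the direction of increasing $x$, is positive at $Z$. But the derivative of $d^2\beta x^{-2}$ is negative, a contradiction.

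So $\Gamma$ is locally an analytic graph over the $y$-axis. By monotonicity, it meets each horizontal line at most once, and the heights that it meets form a symmetric open interval $(-\ell,\ell)$. This interval is not empty, since $\cP(v)=1$. If $\ell<\infty$ and $R$ had a positive limit at $\ell$, then $\Gamma$ would meet the line $y=\ell$.
\end{proof}

The next lemma says that a thin part of the eddy cannot extend far into a stream which is faster than $\sqrt\beta$. Its proof is an iteration of De Giorgi type. We will use it both at infinity and at the degenerate points.

\begin{lemma}\label{ext}
Let $0<s<1-\sqrt\beta$. There are $C_s,\rho_s>0$ such that, for $t\ge0$ and $0<\rho\le\rho_s$,
\[
v(\rho,t)\le s\quad\Longrightarrow\quad\ell\le t+C_s\rho .
\]
\end{lemma}

\begin{proof}
Fix $\bar s\in(s,1-\sqrt\beta)$. Suppose that $v(\rho,t)\le\sigma$ for some $\sigma\in[s,\bar s]$. Then $z=(v-\sigma)^+$ vanishes in $\{x\ge\rho,\ y\ge t\}$. For $\tau\ge t$ let
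\[
N(\tau)=\int_{\{y>\tau\}}|\nabla z|^2\,dX .
\]
Let $\zeta(y)$ be $1$ for $y\le\tau$, be $0$ for $y\ge\tau+\rho$, and be linear in between. We use $\tilde v=\min(v,\sigma)+\zeta z$ in \eqref{min}.

By Poincar\'e's inequality on the slices,
\[
\int|\nabla\tilde v|^2-\int|\nabla v|^2\le C\big(N(\tau)-N(\tau+\rho)\big)-N(\tau).
\]
By Lemma \ref{slice} applied to $z$,
\[
d^2\beta\int_{\{v\ge1,\ y>\tau\}}x^{-2}\,dX\le\frac{\beta}{(1-\bar s)^2}N(\tau)=(1-c)N(\tau),\qquad c>0 .
\]
The same two inequalities give
\[
|\delta\cP|\le\Big(\int_{\{v\ge1,\ y>\tau\}}x^{2d-4}\Big)^{1/2}\Big(\int_{\{y>\tau\}}z^2\Big)^{1/2}\le C\rho^dN(\tau).
\]
If $\rho_s$ is small, \eqref{min} therefore yields
\begin{equation}\label{hole}
N(\tau)\le C\big(N(\tau)-N(\tau+\rho)\big).
\end{equation}
Since $v$ is bounded and superharmonic, Caccioppoli's inequality bounds $N(t)-N(t+\rho)$ by $C\rho^{d+1}$. Iterating \eqref{hole}, we find $\vartheta<1$ such that
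\[
N(t+j\rho)\le C\vartheta^j\rho^{d+1},\qquad j=0,1,2,\dots
\]

Let $0<\delta<1$. If $v(\rho/2,\,t+(j+1)\rho)>\sigma+\delta$, then $z>\delta$ on the cylinder $\{x\le\rho/2,\ t+j\rho<y<t+(j+1)\rho\}$. Lemma \ref{slice} then gives $N(t+j\rho)\ge c\,\delta^2\rho^{d+1}$, which is impossible for $j\ge C\log(2/\delta)$. We have shown that, with constants independent of $\sigma$,
\[
v(\rho,t)\le\sigma\quad\Longrightarrow\quad v\big(\rho/2,\ t+C\rho\log(2/\delta)\big)\le\sigma+\delta .
\]
Apply this repeatedly, starting from $\sigma=s$, with $\delta=2^{-k}(\bar s-s)$ for $k=1,2,\dots$. The series $\sum k2^{-k}$ converges, so $v(2^{-k}\rho,\,t+C_s\rho)\le\bar s<1$ for all $k$. Thus $\Gamma$ does not meet the line $y=t+C_s\rho$.
\end{proof}

Since $v$ is monotone and lies in $L^{2n/(n-2)}$, we have $v(\rho_s,t)\to0$ as $t\to\infty$. Hence $\ell<\infty$. The analytic function $R$ is then not constant, so it is strictly decreasing on $[0,\ell]$. Outside a compact set $v$ is harmonic, so it tends to zero at infinity. Therefore $\psi=x^du/d$ is an eddy with parameters $(\lambda/d,\beta)$, and Theorem \ref{T1}(i) holds. By \eqref{vel} and Lemma \ref{lip}, the velocity is bounded.

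\section{The singularity near the degenerate points}

We work at $T=(0,\ell)$. The other degenerate point is treated by reflection.

\subsection{Arbitrary eddies}
The following lemma rests on the idea behind Wiener's criterion. A boundary which is thick in $\R^n$ forces $u$ to vanish continuously, and this is incompatible with a positive speed on the boundary.

\begin{lemma}\label{cusp}
Let $U\ge0$ be a bounded function of $(x,y)$ near a point $T'=(0,y')$, continuous for $x>0$ and harmonic where it is positive. Let $\Sigma\subset\{x>0\}$ be a $C^1$ arc ending at $T'$. Assume that:
\begin{enumerate}
\item[(a)] $U$ vanishes on one side of $\Sigma$, and on the other side it is positive and $C^1$ up to $\Sigma$, with $x|\nabla U|\ge c_0>0$ on $\Sigma$;
\item[(b)] $U(\tilde x,y)=0$ whenever $(x,y)\in\Sigma$ and $0<\tilde x\le x$.
\end{enumerate}
Then $x=o(|y-y'|)$ as $(x,y)\to T'$ along $\Sigma$.
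\end{lemma}

\begin{proof}
The function $U$ extends to a subharmonic function near $T'$. Put $m(r)=\sup_{B_r(T')}U$. Suppose that there are $Z_j\in\Sigma$ with $r_j=|Z_j-T'|\to0$ and $x(Z_j)\ge\delta r_j$.

By (b), $U$ vanishes on an $(n-1)$-dimensional disc of radius $\delta r_j$ in $\overline{B_{r_j}(T')}$. Comparison with the capacitary potential of this disc in $B_{2r_j}(T')$ gives $m(r_j)\le(1-c)\,m(2r_j)$, where $c=c(\delta)>0$. Hence $m(0+)=0$.

By (a), the measure $\Delta U$ dominates $c_0x^{-1}$ times the surface measure of $\Sigma$ in $\R^n$. Testing with a cut-off function, we get
\[
c_0\int_{\Sigma\cap B_{2r_j}(T')}x^d\,ds\le Cr_j^{n-2}m(4r_j)=o(r_j^{d+1}),
\]
where $ds$ is arclength in the half-plane. But $\Sigma$ contains an arc of length $x(Z_j)/2$ within distance $x(Z_j)/2$ of $Z_j$. So the left-hand side is at least $c(\delta r_j)^{d+1}$, a contradiction.
\end{proof}

\begin{lemma}\label{gamma}
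For every eddy with $\beta>0$, we have $R(\ell-t)=o(t)$ as $t\downarrow0$, and the number $\gamma=\limsup_{X\to T}u^+(X)$ satisfies $\sqrt\beta\le\gamma<1$.
\end{lemma}

\begin{proof}
Since $q_+\ge\sqrt\beta$ on $\Gamma$, Lemma \ref{cusp} applies to $u^+$ and gives the first claim. The function $u^+$ extends to a nonconstant subharmonic function on $\R^n$ which is at most $1$. Hence $\gamma<1$.

Suppose that $\gamma<\gamma_1<\gamma_2<\sqrt\beta$, and choose $r_0$ such that $u^+\le\gamma_1$ on $\overline{B_{r_0}(T)}$. For small $a>0$ let
\[
E=\big\{x^2/b^2+(y-\ell+2a)^2/a^2\le1\big\},
\]
where $b$ is the largest number for which $E\subset\overline D$. Then $E$ touches $\Gamma$ at a point $Z$ off the axis, and $b\le R(\ell-2a)=o(a)$.

Let $u_E$ be harmonic outside $E$, equal to $0$ on $E$ and to $1$ at infinity. It represents the irrotational flow of unit speed past an ellipse if $d=1$, and past a prolate spheroid if $d=2$. By the classical formulas for these flows \cite[Chapters IV and V]{La}, the maximum speed on $\partial E$ tends to $1$ as $b/a\to0$.

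For small $a$ we have $\gamma_2u_E\ge\gamma_1$ on $\partial B_{r_0}(T)$. Hence $u^+\le\gamma_2u_E$ in $B_{r_0}(T)$. Both sides vanish at $Z$, so $q_+(Z)\le\gamma_2(1+o(1))<\sqrt\beta$. This contradicts \eqref{P}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Lemma \ref{gamma} gives the cusp and the inequality $\beta<1$. Existence for $0<\beta<1$ was shown in Section 4.
\end{proof}

\subsection{The velocity of the minimizer at the cusp}
We return to the eddy of Section 4.

\begin{lemma}\label{tip}
We have $\gamma=\sqrt\beta$, and $w(X)\to0$ as $X\to T$. Moreover, $\q(T+rX)\to\sqrt\beta\,\ey$ as $r\to0$, locally uniformly in $\{x>0\}$.
\end{lemma}

\begin{proof}
Since $u^+$ is subharmonic, its averages over $B_r(T)$ converge to $\gamma$. Since also $\limsup_{X\to T}u^+=\gamma$, it follows that
\begin{equation}\label{L1}
u^+(T+r\,\cdot)\to\gamma\quad\text{in }L^1_{\rm loc}(\R^n).
\end{equation}
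Suppose that $\gamma>\sqrt\beta$, and choose $s\in(1-\gamma,1-\sqrt\beta)$ and $\delta<1/C_s$. For small $t>0$ we have $v(\delta t,\ell-t)\le s$. Otherwise $u^+<1-s<\gamma$ on the cylinder $\{x<\delta t,\ \ell-2t<y<\ell-t\}$ for arbitrarily small $t$, contrary to \eqref{L1}. Lemma \ref{ext} now gives $\ell\le\ell-t+C_s\delta t<\ell$, which is absurd. With Lemma \ref{gamma}, this proves $\gamma=\sqrt\beta$.

The set $D$ has density zero at $T$, so $w\to0$ by \eqref{sup}. On any compact subset of $\{x>0\}$, the function $u(T+r\,\cdot)$ is positive and harmonic for small $r$. So \eqref{L1} holds there in $C^1$, and \eqref{vel} gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By standard elliptic theory, $\q$ is continuous up to the axis away from the degenerate points. In view of Sections 2 and 4, it remains to prove (ii) and (iii) at $T$.

\textbf{Step 1. Rescaling by the local radius.} Let $Z_j=(x_j,y_j)\in\Gamma$ tend to $T$, and put
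\[
U_j(x,y)=u(x_jx,\ y_j+x_jy).
\]
By \eqref{vel}, this rescaling does not change velocities. By Lemmas \ref{lip} and \ref{tip}, a subsequence converges locally uniformly in $\{x>0\}$ to a bounded function $U\ge0$. It is nondecreasing in $x$ and in $y$, and $(1,0)\in\partial\{U>0\}$.

After rescaling, the error in \eqref{almost} carries a factor $x_j^d$. So $U$ is a local minimizer of $J$ in $\{x>0\}$. As in Steps 1 and 2 of Proposition \ref{reg}, its free boundary $\Sigma$ is a $C^{1,\alpha}$ curve on which the speed is $\sqrt\beta$. By the one-phase theory \cite{AC}, $\Sigma$ is analytic.

By \eqref{nondeg} and uniform convergence, the functions $U_j$ satisfy the flatness condition of \cite[Theorem 1.3]{DFS} in a fixed small ball around $(1,0)$, for all large $j$. Their free boundaries are therefore uniformly $C^{1,\alpha}$ near $(1,0)$. By Schauder estimates, the normals and the one-sided gradients converge there. In particular $\nabla U_j^-\to0$ uniformly near $(1,0)$.

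Since the sequence $Z_j$ was arbitrary, $q_-\to0$ and $q_+\to\sqrt\beta$ along $\Gamma$ at $T$. More generally, $\q\to0$ along every sequence in $D$ which tends to $T$ and whose distance to $\Gamma$ is $o(x)$. Along sequences in $D$ whose distance to $\Gamma$ is at least $cx$, the same follows from $w\to0$ and interior estimates. Hence $\q\to0$ at $T$ from $D$.

\textbf{Step 2. A maximum principle at $T$.} Let $\Phi$ be a convex function of the velocity with $\Phi(\sqrt\beta\,\ey)=0$. We claim that
\begin{equation}\label{mp}
\limsup_{\Gamma\ni X\to T}\Phi(\q_+)\le0\quad\Longrightarrow\quad\limsup_{\Omega\ni X\to T}\Phi(\q)\le0,
\end{equation}
where $\q_+$ is the outer velocity on $\Gamma$. Indeed, in the physical space $\R^{d+1}$ the Cartesian components of $\q$ are bounded and harmonic outside the eddy. For $\delta>0$, extend $(\Phi(\q)-\delta)^+$ by zero into the eddy. It is bounded and subharmonic in a punctured neighborhood of $T$, and hence across $T$. Its averages over balls centered at $T$ tend to zero by Lemma \ref{tip}. The mean value inequality proves \eqref{mp}.

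Taking $\Phi(\q)=|\q|-\sqrt\beta$, we obtain $\limsup_{\Omega\ni X\to T}q\le\sqrt\beta$.

\textbf{Step 3. The slope tends to zero.} By Step 2, the speed of $U$ is at most $\sqrt\beta$ in $\{U>0\}$, with equality on $\Sigma$. Let $\nu$ be the normal pointing into $\{U>0\}$, and let $\kappa$ be the curvature of $\Sigma$, counted positive where $\{U=0\}$ is convex. Irrotationality gives $\partial_\nu q=-\kappa q$ on $\Sigma$. Hence $\kappa\ge0$.

Suppose that the tangent to $\Sigma$ at $(1,0)$ is not parallel to the axis, and follow $\Sigma$ in the direction of decreasing $x$. The angle between $\Sigma$ and the axis is nondecreasing because $\kappa\ge0$. It is at most $\pi/2$ because $U$ is monotone. So $\Sigma$ reaches the axis at a point $(0,y')$, with $x\ge c|y-y'|$ along the way. This contradicts Lemma \ref{cusp}.

Thus $R'(y_j)\to0$, which proves (ii). Together with Step 1, it gives $\q_+\to\sqrt\beta\,\ey$ along $\Gamma$. Now \eqref{mp} with $\Phi(\q)=|\q-\sqrt\beta\,\ey|$ proves (iii).
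\end{proof}

\section{The limiting profiles}

In this section $d=2$, so that $n=5$ and $\theta=3/5$. Let $v_\beta$ be a monotone minimizer. Its vorticity parameter is $\omega_\beta=\lambda/2=3\mu_\beta/20$. The eddy in Theorem \ref{T3} is the dilation of this one which has parameter $\omega$. Constants are now independent of $\beta$.

\begin{proof}[Proof of Theorem \ref{T3}(i)]
By \eqref{coer},
\[
(1-\beta)\mu_0\le(1-\beta)\int|\nabla v_\beta|^2\le\mu_\beta\le\mu_0 .
\]
So $\mu_\beta\to\mu_0$, and $v_\beta$ is a minimizing sequence for $\beta=0$. By Proposition \ref{exist}, a subsequence converges weakly to a monotone minimizer $v_0$. The norms converge, so the convergence is strong.

The spherical rearrangement $v_0^*$ is also a minimizer, because for $d=2$ it preserves $\cP$. By Lemma \ref{basic}, the set $\{v_0^*=1\}$ is a sphere, say of radius $a$. Hence $\cP$ is differentiable at $v_0^*$, and $-\Delta v_0^*=\lambda I_{B_a}$. Thus $v_0^*=(a/|X|)^3$ outside $B_a$, it is quadratic inside, and $\lambda a^2=15$. This is Hill's vortex. Its gradient vanishes only at the origin, so the theorem of Brothers and Ziemer \cite{BZ} shows that $v_0$ is a translate of $v_0^*$. Being monotone, $v_0$ equals $v_0^*$. The claim follows from \eqref{vel} and $\omega_\beta\to\omega_0$.
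\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
Write $v=v_\beta$, $\bar v=\min(v,1)$, $S=R^2$ and
\[
M=\int_\Omega|\q-\ey|^2x\,dx\,dy .
\]
By \eqref{vel}, $\int|\nabla\bar v|^2dX=4M+2\int S\,dy$. Also
\[
1=\cP(v)=-\frac14\int_Dw_x\,x^4\,dx\,dy\le\Big(\int|\nabla w|^2dX\Big)^{1/2}\Big(\frac1{96}\int S^3dy\Big)^{1/2}.
\]
Therefore
\begin{equation}\label{low}
\mu_\beta=4M+2\eps\int S\,dy+\int|\nabla w|^2dX\ \ge\ 4M+2\eps\int S\,dy+\frac{96}{\int S^3dy}.
\end{equation}
Put $\Lambda=\frac12\log(1/\eps)$, and define $\rho$, $L$ and $A$ by
\[
A=\eps\rho^2L=\frac{\Lambda\rho^4}{L}=\frac1{\rho^6L}.
\]
Then $L/\rho=(\Lambda/\eps)^{1/2}$, $\log(L/\rho)\sim\Lambda$ and $A=\sqrt\eps\,\rho^{-2}$. We will show that $s_\eps(\eta)=\rho^{-2}S(L\eta)$ converges to the even minimizer of
\[
F(s)=\int_\R(s'^2+2s)\,d\eta+\frac{96}{\int_\R s^3\,d\eta},\qquad0\le s\in H^1\cap L^1,\quad s\not\equiv0 .
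\]

\textbf{Step 1. Upper bound.} Let $s=r^2$, where $r\ge0$ is Lipschitz with compact support, and put $\tilde S(y)=\rho^2s(y/L)$. Let $\zeta$ be a cut-off function equal to $1$ on $[0,1]$ and supported in $[0,2]$. The function
\[
\tilde v=\min(1,\tilde S/x^2)\,\zeta(x/L)+12\,(\tilde S-x^2)^+\Big/\int\tilde S^3dy
\]
satisfies $\cP(\tilde v)=1$. Direct integration in $x$ gives
\[
\cE_\beta(\tilde v)\le\int\tilde S'^2\log\frac{2L}{\tilde S^{1/2}}\,dy+2\eps\int\tilde S\,dy+\frac{96}{\int\tilde S^3dy}+O\Big(\frac{\rho^4}L+\frac{A\rho^2}{L^2}\Big)=A\big(F(s)+o(1)\big).
\]
Such functions $s$ are dense among the admissible ones. Hence
\begin{equation}\label{up}
\limsup_{\eps\to0}\mu_\beta/A\le\inf F .
\end{equation}
In particular, \eqref{low} gives $M\le CA$ and $\int s_\eps\,d\eta\le C$.

\textbf{Step 2. A rough bound for $R_0=R(0)$.} Lemma \ref{slice} gives $\int|\nabla_\xi\bar v|^2dX\ge2\int S\,dy$, so $\int\bar v_y^2\,dX\le4M$. Since $\bar v(x,0)=1$ for $x<R_0$,
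\[
\int_0^{R_0}(1-\bar v(x,y))^2x^3\,dx\le4M|y| .
\]
By monotonicity, $\bar v\ge\frac12$ on $\{x\le R_0/2,\ |y|\le cR_0^4/M\}$. Lemma \ref{slice} now gives
\[
cR_0^6/M\le\int|\nabla\bar v|^2dX\le C\rho^2L .
\]
Hence $R_0\le R_1:=C\Lambda^{1/6}\rho$.

\textbf{Step 3. Duality.} Let $L\Lambda^{-2}\le h\le L$. Let $g(y)$ be Lipschitz with compact support, and put
\[
\varphi=g(y)\min\Big\{1,\ \frac{\log^+(h/x)}{\log(h/R_1)}\Big\}.
\]
Here $\log(h/R_1)\sim\Lambda$, uniformly in $h$. The field $\q I_\Omega-\ey$ is divergence free in $\R^3$. Therefore
\[
\frac12\int g'S\,dy=\int_D\varphi_y\,x\,dx\,dy=\int_\Omega(\q-\ey)\cdot\nabla\varphi\ x\,dx\,dy .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{dual}
\Big(\int g'S\,dy\Big)^2\le4M\Big(\frac{1+o(1)}\Lambda\int g^2dy+\frac{Ch^2}{\Lambda^2}\int g'^2dy\Big).
\end{equation}

\textbf{Step 4. Compactness and lower bound.} Let $\bar S(h)$ be the mean of $S$ over $(0,h)$. In \eqref{dual} take for $g$ the tent function of height $1$ on $(0,2h)$. This gives
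\[
\bar S(h)-\bar S(2h)\le C(Mh/\Lambda)^{1/2}\le C\rho^2(h/L)^{1/2}.
\]
Sum over dyadic $h\in[L\Lambda^{-2},L]$, and use $\bar S(L)\le C\rho^2$ and the monotonicity of $S$. We obtain $s_\eps(\eta)\le C$ for $|\eta|\ge2\Lambda^{-2}$. Everywhere we have $s_\eps\le C\Lambda^{1/3}$, by Step 2, and $s_\eps\le C/|\eta|$.

By Helly's theorem, a subsequence of $s_\eps$ converges for $\eta\ne0$ to an even function $s$ which is nonincreasing in $|\eta|$. By the bounds just obtained, the convergence holds in $L^3(\R)$. Now use \eqref{dual} with $h=L$ and $g(y)=G(y/L)$, where $G\in C_0^\infty(\R)$. In the limit,
\[
\Big(\int G's\,d\eta\Big)^2\le\Big(\liminf\frac{4M}A\Big)\int G^2d\eta .
\]
Thus $\int s'^2\le\liminf4M/A$. With \eqref{low}, \eqref{up} and Fatou's lemma, this shows that $s$ minimizes $F$ and that $\mu_\beta/A\to F(s)$.

\textbf{Step 5. The profile.} Put $k=12/\int s^3$. Variations of $s$ in $\{s>0\}$ give $-s''+1=k^2s^2$. Variations of the independent variable show that $s'^2-2s+\frac23k^2s^3$ is constant on $\R$. This constant is zero by integrability. Hence
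\[
s(\eta)=s_0\cl^2\big(\eta/\sqrt{2s_0}\big),\qquad s_0=\sqrt3/k .
\]
The relation $k\int s^3=12$ determines $k$ uniquely, so the whole family $s_\eps$ converges.

The variations $s\mapsto\tau s$ and $s\mapsto s(\tau\,\cdot)$ show that $\int s'^2$ and $\int2s$ are $\frac23$ and $\frac53$ times $96/\int s^3=8k$. Thus $F(s)=80k/3$, and
\[
\omega_\beta=\tfrac3{20}\mu_\beta\sim4kA=4k\sqrt\eps\,\rho^{-2}.
\]
We conclude that $R(L\sqrt{2s_0}\,\eta)/(\rho\sqrt{s_0})\to\cl(\eta)$ for $\eta\neq0$, where
\[
\omega_\beta\,(\rho\sqrt{s_0})^2\sim4\sqrt{3\eps},\qquad\frac{L\sqrt{2s_0}}{\rho\sqrt{s_0}}=\sqrt{\frac{\log(1/\eps)}\eps}.
\]
These relations are invariant under the dilation which takes $\omega_\beta$ to $\omega$. Since $R$ is monotone and $\cl$ is continuous, the two scales may be replaced by the asymptotically equal ones $R_*$ and $L_*$.
\end{proof}

\end{document}
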